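\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Real}{Re}

\newtheorem{thrm}{Theorem}
\newtheorem{coro}[thrm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}

\title[Outer automorphisms of coronas]{Coronas without continuous trace\\
have outer automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L40, 46L05, 03E50, 03E75}

\begin{document}

\begin{abstract}
Assume the Continuum Hypothesis. We prove that the corona of a separable
non-unital C*-algebra has an outer automorphism that is inner on every
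separable subalgebra if and only if the corona is not a finite direct sum of
homogeneous algebras, and that it then has $2^{\fc}$ such automorphisms. This
confirms the Coskey--Farah conjecture for all coronas other than bundles of
matrix algebras. We also confirm it for all algebras with an approximate unit
of projections. In a prime corona, such as the Calkin algebra, every
nonseparable subalgebra has an automorphism of the corona that is not inner
on it.
\end{abstract}

\maketitle

Let $A$ be a separable non-unital C*-algebra, $\cM(A)$ its multiplier algebra,
and $\cQ(A)=\cM(A)/A$ its corona. When $A$ is the algebra of compact operators,
$\cQ(A)$ is the Calkin algebra, and Brown, Douglas and Fillmore asked whether it
has outer automorphisms (\cite{BDF}). It does under the Continuum Hypothesis, CH
(Phillips--Weaver, \cite{PW}), and it does not under Todorcevic's Axiom, TA
(Farah, \cite{Fa:All}). The last section of \cite{Fa:All} records Elliott's
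suggestion to study the same question for other coronas, and Coskey and Farah
conjectured that the same pattern holds for all of them (\cite{CF}). They call an
automorphism of $\cQ(A)$ \emph{trivial} if its graph, pulled back to $\cM(A)^2$,
is Borel in the strict topology. There are at most $\fc=2^{\aleph_0}$ trivial
automorphisms. One half of the conjecture says that forcing axioms make all
automorphisms trivial, and it was proved by Vignati (\cite{Vi:Rigidity}). The
other half, \cite[Conjecture~1.2]{CF}, says that CH gives nontrivial
automorphisms of every $\cQ(A)$. We prove the noncommutative part of this half.

An automorphism is \emph{locally inner} if it agrees with an inner automorphism
on each separable subalgebra. A unital C*-algebra has \emph{continuous trace} if
and only if it is a finite direct sum of homogeneous algebras, that is, the
algebra of sections of a locally trivial bundle of matrix algebras over a compact
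Hausdorff space.

\begin{thrm}\label{T.main}
Assume CH. For every separable non-unital C*-algebra $A$ the following are
equivalent.
\begin{enumerate}
\item $\cQ(A)$ does not have continuous trace.
\item Some locally inner automorphism of $\cQ(A)$ is outer.
\item $\cQ(A)$ has $2^{\fc}$ locally inner automorphisms.
\end{enumerate}
\end{thrm}

\begin{coro}\label{C.main}
Let $A$ be separable and non-unital. Suppose that $\cQ(A)$ does not have
continuous trace, or that $A$ has an increasing approximate unit of projections.
Then CH implies that $\cQ(A)$ has $2^{\fc}$ nontrivial automorphisms, while TA
and Martin's Axiom imply that it has none.
\end{coro}

The last clause is Vignati's theorem; the version of TA used in
\cite{Vi:Rigidity} is equivalent to the usual one by \cite{Moore}.

Earlier constructions are of three kinds, each tied to a special feature of $A$.
The first goes back to Rudin (\cite{Rudin}) and uses model-theoretic saturation.
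It applies when $\cQ(A)$ is a reduced product, and to some continuous analogues
of reduced products (\cite{FH}, \cite{FS}). The second uses diagonal unitaries
with slowly varying entries. It was introduced in \cite[\S1]{Fa:All}, and in
\cite{CF} it was extended to simple algebras, stable algebras, and algebras with
a non-unital primitive quotient. The third uses homeomorphisms of small support,
and covers $C_0(Y)$ for noncompact manifolds $Y$ (\cite{Vi:Nontrivial}). As
pointed out in the introduction to \cite{CF}, there are algebras with an
approximate unit of projections to which neither of the first two methods
applies. See \cite{FGVV} for a survey.

Theorem~\ref{T.main} needs no such feature. It applies whenever $\cQ(A)$ is not
subhomogeneous. For example, it applies to $C_0(Y)\otimes B$ for every
noncompact, locally compact, Polish space $Y$ and every separable $B$ that is not
subhomogeneous, because $B$ embeds into this corona. Here $B$ may be the
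Jiang--Su algebra and $Y$ may have no homeomorphisms other than the identity.

The proof also shows exactly where these automorphisms can be wild. In the case
of prime coronas the answer is particularly simple.

\begin{thrm}\label{T.prime}
Assume CH, and let $A$ be a separable non-unital C*-algebra such that $\cQ(A)$ is
prime; for example, let $A$ be simple or primitive. If $D$ is a nonseparable
C*-subalgebra of $\cQ(A)$, then the locally inner automorphisms of $\cQ(A)$ have
$2^{\fc}$ distinct restrictions to $D$. In particular, one of them does not agree
on $D$ with any inner automorphism.
\end{thrm}

The outer automorphism of the Calkin algebra constructed in \cite{Fa:All} is
inner on the atomic masa. By contrast, we obtain automorphisms that send this
masa to a masa with no lift to a masa of $\cB(H)$ (Corollary~\ref{C.masa}).

Two questions are not settled here. We do not treat coronas of continuous trace
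in general, and these include all commutative coronas. We also do not decide
whether an automorphism of the Calkin algebra can fail to be locally inner.

\subsection{Terminology and notation}\label{S.notation}
From now on $A$ is any $\sigma$-unital, non-unital C*-algebra of cardinality
$\fc$. Separability is needed only when trivial automorphisms are mentioned. We
write $\cM=\cM(A)$ and $\cQ=\cQ(A)$, and $\pi\colon\cM\to\cQ$ is the quotient
map. Every multiplier is the strict limit of a sequence in $A$, so $\cM$ has
cardinality $\fc$. Subalgebras are C*-subalgebras and ideals are closed. For a
subalgebra $S$ of $\cQ$, its commutant $S'$ and its bicommutant $S''$ are always
computed in $\cQ$. An automorphism is \emph{inner on $D$} if it agrees on $D$
with an inner automorphism.

Fix a strictly positive $a\in A$ and let
\[
\|x\|_a=\|xa\|+\|ax\|\qquad(x\in\cM).
\]
On a closed ball of $\cM$ this norm is complete and induces the strict topology.
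Multiplication and the adjoint are strictly continuous on bounded sets, and the
C*-norm is strictly lower semicontinuous.

Fix also an approximate unit $(e_n)$ of positive contractions in $A$ such that
$e_{n+1}e_n=e_n$. Then $\lim_n\|(1-e_n)x\|=\|\pi(x)\|$ for $x\in\cM$. We use the
existence of quasicentral approximate units in the following form
(\cite[\S1]{Arv}): for every $m$, every finite $F\subseteq\cM$ and every $\e>0$,
some convex combination $f$ of the elements $e_n$, $n\geq m$, satisfies
$\|[f,x]\|<\e$ for all $x\in F$.

\subsubsection*{An outline of the proof}
As in \cite{PW}, we build a binary tree of height $\omega_1$ whose nodes are
inner automorphisms restricted to separable subalgebras. At a successor stage one
needs a unitary that commutes with a given separable subalgebra and is not
central. At a limit stage one needs to merge a coherent sequence of unitaries
into one. The limit stages are the main difficulty in \cite{PW}, where they are
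handled by keeping the automorphisms asymptotically inner.

In \S\ref{S.coherent} we isolate a subgroup of the unitary group of the relative
commutant. It contains all exponentials and it is closed under the infinite
products that occur at limit stages. Since nothing about $A$ is used there, the
tree can be built in any corona as long as the successor stages go through
(\S\ref{S.tree}). In \S\ref{S.commutant} we show that they fail only when $\cQ$
has continuous trace. This is an analogue of the Akemann--Pedersen theorem that a
separable C*-algebra has only trivial central sequences exactly when it has
continuous trace (\cite{AP}). Theorem~\ref{T.prime} is proved in
\S\ref{S.prime} and Corollary~\ref{C.main} in \S\ref{S.projections}.

\section{Coherent sequences of unitaries}\label{S.coherent}

No additional axioms are used in this section. For a countable set
$X\subseteq\cM$, let $\cN(X)$ be the set of all unitaries $u\in\cQ$ with the
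following property. For every finite $F\subseteq X$ and every $\e>0$ there is a
unitary $w\in\cM$ such that
\[
\pi(w)=u,\qquad \|w-1\|_a<\e,\qquad \|[w,x]\|<\e\quad\text{for all }x\in F.
\]
We call $w$ an \emph{$(F,\e)$-lift} of $u$. Clearly $X\subseteq Y$ implies
$\cN(Y)\subseteq\cN(X)$, and every element of $\cN(X)$ commutes with $\pi[X]$.

\begin{lemma}\label{L.group}
Let $X\subseteq\cM$ be countable.
\begin{enumerate}
\item $\cN(X)$ is a subgroup of the unitary group of $\cQ$.
\item If $h\in\cQ$ is self-adjoint and commutes with $\pi[X]$, then
$\exp(ih)\in\cN(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For unitaries $v,w$ and any $x$ in $\cM$ we have
\begin{equation}\label{E.subadditive}
\begin{aligned}
\|vw-1\|_a&\leq\|v-1\|_a+\|w-1\|_a,\\
\|[vw,x]\|&\leq\|[v,x]\|+\|[w,x]\|.
\end{aligned}
\end{equation}
The first inequality follows from $(vw-1)a=v(w-1)a+(v-1)a$ and
$a(vw-1)=a(v-1)w+a(w-1)$. In addition $\|w^*-1\|_a=\|w-1\|_a$ and
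$\|[w^*,x]\|=\|[w,x]\|$.

(2) Fix a finite $F\subseteq X$ and a self-adjoint lift $k$ of $h$. Take an
approximate unit $(f_n)$ for $A$ such that $\|[f_n,x]\|\to0$ for $x\in F$, and
let $k_n=(1-f_n)k(1-f_n)$. Then $\pi(k_n)=h$ and $\|k_n\|_a\to0$. For $x\in F$ we
have
\[
\|[k_n,x]-(1-f_n)[k,x](1-f_n)\|\to0,
\]
and $[k,x]\in A$. Hence $\|[k_n,x]\|\to0$. The unitaries $w_n=\exp(ik_n)$ lift
$\exp(ih)$, and they satisfy $\|w_n-1\|_a\leq\|k_n\|_a$ and
$\|[w_n,x]\|\leq\|[k_n,x]\|$.
\end{proof}

The next proposition takes care of all limit stages. Its conclusion has the same
form as its hypothesis, and so it can be iterated transfinitely.

\begin{prop}\label{P.limit}
Let $X_0\subseteq X_1\subseteq\cdots$ be countable subsets of $\cM$, and let
$u_n$ be unitaries in $\cQ$ such that $u_n^*u_{n+1}\in\cN(X_n)$ for all $n$. Then
there is a unitary $u\in\cQ$ such that $u_n^*u\in\cN(X_n)$ for all $n$.
\end{prop}

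\begin{proof}
Choose increasing finite sets $F_n\subseteq X_n$ with
$\bigcup_nF_n=\bigcup_nX_n$. We recursively choose an $(F_n,2^{-n})$-lift $w_n$
of $u_n^*u_{n+1}$. Writing $v_0=1$ and $v_n=w_0\cdots w_{n-1}$, we also require
\begin{equation}\label{E.right}
\|av_n(w_n-1)\|<2^{-n}.
\end{equation}
This is possible because $av_n$ belongs to $A$ and is known before $w_n$ is
chosen, and $w_n$ can be taken as close to $1$ in the strict topology as we wish.

We have $v_{n+1}-v_n=v_n(w_n-1)$. Therefore $\|(v_{n+1}-v_n)a\|<2^{-n}$, and
$\|a(v_{n+1}-v_n)\|<2^{-n}$ by \eqref{E.right}. So $(v_n)$ converges strictly,
and its limit $v$ is a unitary. The unitary $t_m=v_m^*v$ is the strict limit of
$w_mw_{m+1}\cdots w_n$ as $n\to\infty$. By \eqref{E.subadditive} and lower
semicontinuity of the norm,
\begin{equation}\label{E.tail}
\|t_m-1\|_a\leq2^{1-m},\qquad \|[t_m,x]\|\leq2^{1-m}\quad\text{for }x\in F_m.
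\end{equation}
Let $u=u_0\pi(v)$. Since $\pi(v_m)=u_0^*u_m$, we have $\pi(t_m)=u_m^*u$.

Fix $n$, a finite $F\subseteq X_n$, and $\e>0$. Choose $m\geq n$ such that
$F\subseteq F_m$ and $2^{1-m}<\e/2$. The unitary $u_n^*u_m$ is a finite product
of elements of $\cN(X_n)$, so by Lemma~\ref{L.group} it has an $(F,\e/2)$-lift
$w$. By \eqref{E.subadditive} and \eqref{E.tail}, $wt_m$ is an $(F,\e)$-lift of
$u_n^*u$.
\end{proof}

\section{A tree of automorphisms}\label{S.tree}

\begin{thm}\label{T.tree}
Assume CH. For a subalgebra $D$ of $\cQ$ the following are equivalent.
\begin{enumerate}
\item $D\subseteq S''$ for some separable subalgebra $S$ of $\cQ$.
\item Every locally inner automorphism of $\cQ$ is inner on $D$.
\item The locally inner automorphisms of $\cQ$ have fewer than $2^{\fc}$ distinct
restrictions to $D$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1) and let $\Phi$ be locally inner. Fix a unitary $u$ that implements
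$\Phi$ on $S$. Given $d\in D$, let $v$ be a unitary that implements $\Phi$ on
$C^*(S,d)$. Then $u^*v\in S'$, hence $u^*v$ commutes with $d$ and
$\Phi(d)=vdv^*=udu^*$. This proves (2). Since $\cQ$ has at most $\fc$ unitaries,
(2) implies (3).

Now assume that (1) fails. Enumerate $\cM$ as $m_\xi$, for $\xi<\omega_1$. For
every $s\in2^{<\omega_1}$ we shall find a countable set $X_s\subseteq\cM$ and a
unitary $u_s\in\cQ$ such that the following conditions hold.
\begin{enumerate}
\item[(a)] If $s\subseteq t$, then $X_s\subseteq X_t$ and $u_s^*u_t\in\cN(X_s)$.
\item[(b)] If $s$ has length $\xi$ and $t$ is one of its immediate successors
$s0,s1$, then $m_\xi\in X_t$ and $\pi(m_\xi)\in u_t\pi[X_t]u_t^*$.
\item[(c)] For every $s$ there is $d\in D\cap\pi[X_{s0}]\cap\pi[X_{s1}]$ such
that $u_{s0}du_{s0}^*\neq u_{s1}du_{s1}^*$.
\end{enumerate}
Start with $X_\emptyset=\emptyset$ and $u_\emptyset=1$.

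Suppose $s$ has length $\xi$ and $X_s,u_s$ have been chosen. Obtain $Y$ from
$X_s$ by adding $m_\xi$ and a lift of $u_s^*\pi(m_\xi)u_s$, and let
$S=C^*(\pi[Y])$. Since $D\not\subseteq S''$, some self-adjoint $h\in S'$ does not
commute with some $d\in D$. Differentiating at $0$ shows that $\exp(i\theta h)$
does not commute with $d$ for some real $\theta$. Obtain $X_{s0}=X_{s1}$ from $Y$
by adding a lift of $d$, and let
\[
u_{s0}=u_s,\qquad u_{s1}=u_s\exp(i\theta h).
\]
By Lemma~\ref{L.group} we have $\exp(i\theta h)\in\cN(Y)\subseteq\cN(X_s)$, and
(a) is preserved because each $\cN(X_r)$, $r\subseteq s$, is a group. Condition
(b) holds because $\exp(i\theta h)$ commutes with $u_s^*\pi(m_\xi)u_s$, and (c)
holds by the choice of $\theta$.

Suppose $t$ has limit length and all of its proper initial segments have been
dealt with. Choose an increasing sequence $(s_n)$ of such segments with union
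$t$. Let $X_t=\bigcup_nX_{s_n}$, and use Proposition~\ref{P.limit} to find $u_t$
such that $u_{s_n}^*u_t\in\cN(X_{s_n})$ for all $n$. If $s\subsetneq t$, then
$s\subseteq s_n$ for some $n$, and
\[
u_s^*u_t=(u_s^*u_{s_n})(u_{s_n}^*u_t)\in\cN(X_s).
\]
This completes the recursion.

Fix $b\in2^{\omega_1}$. By (b), every countable subset of $\cM$ is included in
$X_s$ for some $s\subseteq b$. By (a), the formula
\[
\Phi_b(\pi(x))=u_s\pi(x)u_s^*\qquad(s\subseteq b,\ x\in X_s)
\]
defines a map $\Phi_b\colon\cQ\to\cQ$. It agrees with an inner automorphism on
every countable set, so it is an isometric *-homomorphism that is inner on every
separable subalgebra. It is surjective by (b). By (c), distinct branches give
automorphisms with distinct restrictions to $D$. There are
$2^{\aleph_1}=2^{\fc}$ branches, and so (3) fails.
\end{proof}

\section{Relative commutants}\label{S.commutant}

We return to ZFC. In order to apply Theorem~\ref{T.tree} we need a supply of
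elements of $S'$. We first find operators that almost commute with $S$ in an
irreducible representation, then move them into the algebra, and finally assemble
them into an element that commutes with $S$ exactly. The first lemma is an
instance of the convexity argument that also gives quasicentral approximate units
(cf.\ \cite{Arv}, \cite{AP}).

\begin{lemma}\label{L.convex}
Let $\rho\colon B\to\cB(H)$ be an irreducible representation of a C*-algebra, let
$F\subseteq B$ be finite, $y\in B$, and $\e,c>0$. Suppose $T\in\cB(H)$ is a
self-adjoint contraction such that $\|[T,\rho(x)]\|<\e$ for $x\in F$ and
$\|[T,\rho(y)]\|>c$. Then there is a self-adjoint contraction $h\in B$ such that
$\|[h,x]\|<\e$ for $x\in F$ and $\|[h,y]\|>c$.
\end{lemma}

\begin{proof}
Identify $\cB(H)$ with a direct summand of $B^{**}$. Then $T\in B^{**}$ and
$\|[T,x]\|=\|[T,\rho(x)]\|$ for all $x\in B$. Choose $\psi\in B^*$ of norm one
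with $\Real\psi([T,y])>c$. Let $C$ be the set of all self-adjoint contractions
$h\in B$ such that $\Real\psi([h,y])>c$. This set is convex, and by Kaplansky's
density theorem $T$ belongs to its weak* closure.

Equip $B^F$ with the maximum norm. If no $h\in C$ is as required, then the convex
set $\{([h,x])_{x\in F}\mid h\in C\}$ is disjoint from the open $\e$-ball of
$B^F$. By the Hahn--Banach theorem, some functional of norm one on $B^F$ has real
part at least $\e$ on this set. Passing to the weak* limit gives
$\max_{x\in F}\|[T,x]\|\geq\e$, a contradiction.
\end{proof}

When the sequence $(y_k)$ is constant, the next lemma is a special case of the
countable degree-$1$ saturation of coronas (\cite{FH}). We need to let $y_k$ vary
as well.

\begin{lemma}\label{L.window}
Let $S$ be a separable subalgebra of $\cQ$ and $c>0$. Suppose $h_k$ are
self-adjoint contractions and $y_k$ are contractions in $\cQ$ such that
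$\|[h_k,x]\|\to0$ for every $x\in S$ and $\|[h_k,y_k]\|>c$ for every $k$. Then
there are $h\in S'$ and $y\in\cQ$ such that $[h,y]\neq0$. If the sequence $(y_k)$
is constant, then we can take $y=y_0$.
\end{lemma}

\begin{proof}
Let $x_j\in\cM$ be such that the $\pi(x_j)$ are dense in $S$. Passing to a
subsequence, assume $\|[h_k,\pi(x_j)]\|<2^{-k}$ for $j\leq k$. Lift $h_k$ to a
self-adjoint contraction $H_k$ and $y_k$ to a contraction $Y_k$, taking $(Y_k)$
constant if $(y_k)$ is. Let $G_k=\{x_0,\dots,x_k,H_k,Y_k\}$.

At stage $k$ of a recursion we choose three elements of $A$, in the order listed.
Each is formed from terms $e_n$ whose indices are larger than $k$ and larger than
all indices used before.
\begin{enumerate}
\item[(i)] A convex combination $f_k$ of the $e_n$ such that
$\|[f_k,x]\|<2^{-k}$ for $x\in G_k$ and $\|(1-f_k)[H_k,x_j]\|<2^{-k}$ for
$j\leq k$.
\item[(ii)] An element $b_k=e_n-e_m$, with $m<n$, such that
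$\|b_k[H_k,Y_k]b_k\|>c$.
\item[(iii)] A convex combination $f_k'$ of the $e_n$ such that
$\|[f_k',x]\|<2^{-k}$ for $x\in G_k$.
\end{enumerate}
For (i) and (iii) see \S\ref{S.notation}. For (ii), note that
$\|(1-e_m)[H_k,Y_k](1-e_m)\|>c$ for every $m$, and that $e_n-e_m$ converges
strictly to $1-e_m$.

The elements $g_k=f_k'-f_k=f_k'(1-f_k)$ are pairwise orthogonal positive
contractions. They satisfy $g_kb_k=b_k=b_kg_k$, $g_ke_k=0$, and
$\|[g_k,x]\|<2^{1-k}$ for $x\in G_k$. Hence the series
\[
H=\textstyle\sum_kg_kH_kg_k
\]
converges strictly to a contraction in $\cM$. For $j\leq k$ we have
\[
\|[g_kH_kg_k,x_j]\|\leq\|g_k[H_k,x_j]g_k\|+2\|[g_k,x_j]\|\leq5\cdot2^{-k}.
\]
So $[H,x_j]$ is the sum of a norm-convergent series in $A$, and $h=\pi(H)$
belongs to $S'$.

Let $Y=Y_0$ if $(Y_k)$ is constant, and $Y=\sum_kg_kY_kg_k$ otherwise. Since
$Hb_k=g_kH_kb_k$, we have $(H-H_k)b_k=[g_k,H_k]b_k$. In this way we see that each
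of $(H-H_k)b_k$, $b_k(H-H_k)$, $(Y-Y_k)b_k$ and $b_k(Y-Y_k)$ has norm at most
$2^{1-k}$. Therefore
\[
\|b_k[H,Y]b_k\|\geq\|b_k[H_k,Y_k]b_k\|-2^{3-k}>c-2^{3-k}.
\]
As $b_k\to0$ strictly, $[H,Y]\notin A$. So $y=\pi(Y)$ is as required.
\end{proof}

\begin{thm}\label{T.center}
There is a separable subalgebra $S$ of $\cQ$ such that $S'$ is the center of
$\cQ$ if and only if $\cQ$ has continuous trace.
\end{thm}

\begin{proof}
If $\cQ$ has continuous trace, then it is finitely generated as a module over its
center, because homogeneous algebras are locally trivial (\cite{Fell}) and the
base space is compact. Let $S$ be generated by a finite set of module generators.

Conversely, suppose $S$ is separable and $S'$ is the center. We claim that there
are $\e>0$ and a finite self-adjoint set $F$ of contractions in $S$ with the
following property.
\begin{enumerate}
\item[($*$)] If $\rho\colon\cQ\to\cB(H)$ is irreducible and $T\in\cB(H)$ is a
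self-adjoint contraction that has both $0$ and $1$ as eigenvalues, then
$\|[T,\rho(x)]\|\geq\e$ for some $x\in F$.
\end{enumerate}
For any $\rho$ and $T$ as in ($*$), a partial isometry $Y$ of rank one between
the two eigenspaces satisfies $\|[T,Y]\|=1$. By Kaplansky's density theorem there
is a contraction $y\in\cQ$ such that $\|[T,\rho(y)]\|>1/2$. Now suppose that the
claim fails, and let $F$ increase to a dense subset of the unit ball of $S$ while
$\e$ decreases to $0$. Lemma~\ref{L.convex} provides sequences that satisfy the
assumptions of Lemma~\ref{L.window} with $c=1/2$. Then $S'$ has a non-central
element, a contradiction. Fix $F$ and $\e$ as in the claim.

We first show that the dimensions of irreducible representations of $\cQ$ are
bounded. Fix $m>2/\e$, an irreducible $\rho\colon\cQ\to\cB(H)$, and a unit vector
$\xi\in H$. Let $P_j$ be the projection onto the span of the vectors obtained by
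applying at most $j$ elements of $\rho[F]$ to $\xi$, and let $R_j=P_j-P_{j-1}$,
with $P_{-1}=0$. Since $F$ is self-adjoint, for $x\in\rho[F]$ we have
\[
[P_j,x]=R_jxR_{j+1}-R_{j+1}xR_j.
\]
The $R_j$ are pairwise orthogonal, so $T=\frac1m\sum_{j<m}P_j$ satisfies
$\|[T,x]\|\leq2/m<\e$. Also $T\xi=\xi$, and $T$ vanishes on the range of
$1-P_{m-1}$. By ($*$) we have $P_{m-1}=1$, and therefore
$\dim H\leq N=(|F|+1)^m$.

For $n\leq N$, the unital *-homomorphisms from $\cQ$ into $M_n(\bbC)$ form a
compact space under pointwise convergence. The set $I_n$ of irreducible ones is
closed in this space. Indeed, suppose a net $(\rho_\lambda)$ in $I_n$ converges
to $\rho$ and a projection $T\neq0,1$ commutes with $\rho[\cQ]$. Then
$\rho_\lambda$ and $T$ violate ($*$) for large $\lambda$.

Let $J_n=\bigcap_{\rho\in I_n}\ker\rho$, with $J_n=\cQ$ if $I_n$ is empty. Every
pure state that vanishes on $J_n$ is a weak* limit of vector states of
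representations in $I_n$ (\cite[\S3.4]{Dix}). By the compactness of $I_n$ and of
the unit sphere of $\bbC^n$, it is itself such a vector state. Thus all
irreducible representations of $\cQ/J_n$ are $n$-dimensional. It follows that
$J_n+J_{n'}=\cQ$ for $n\neq n'$. Since $\bigcap_{n\leq N}J_n=0$, we conclude that
$\cQ\cong\bigoplus_{n\leq N}\cQ/J_n$ is a finite direct sum of homogeneous
algebras.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
We have $\cQ\subseteq S''$ if and only if $S'$ is the center of $\cQ$. By
Theorem~\ref{T.center}, the three conditions in Theorem~\ref{T.main} are the
negations of the three conditions in Theorem~\ref{T.tree} for $D=\cQ$. Note here
that $\cQ$ has at most $2^{\fc}$ automorphisms.
\end{proof}

\section{Prime coronas}\label{S.prime}

Voiculescu proved that every separable unital subalgebra of the Calkin algebra is
equal to its relative bicommutant (\cite{Voi}). Pedersen asked whether this holds
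in every simple corona (\cite{Ped}), and Giordano and Ng gave a positive answer
for coronas of stable algebras (\cite{GN}). Farah proved the analogous statement
for ultraproducts of primitive algebras (\cite{Fa:Bicommutant}). The proof below
is close in spirit to the last of these results. It uses the following theorem of
Hadwin (\cite{Had}).

\begin{thm}[Hadwin]\label{T.Hadwin}
Let $H$ be separable, let $S$ be a separable unital subalgebra of $\cB(H)$, and
let $y\in\cB(H)\setminus S$. Then there is a bounded sequence $(T_k)$ in $\cB(H)$
such that $\|[T_k,x]\|\to0$ for all $x\in S$ and $\|[T_k,y]\|\not\to0$. \qed
\end{thm}

\begin{thm}\label{T.bicommutant}
The corona $\cQ$ is prime if and only if $S''=S$ for every separable unital
subalgebra $S$ of $\cQ$.
\end{thm}

\begin{proof}
Suppose $\cQ$ is prime, and fix $S$ and a contraction $y\in\cQ\setminus S$. We
first find a separable prime subalgebra $B$ that includes $S\cup\{y\}$. Let
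$B_0=C^*(S,y)$. Given a separable $B_n$, fix a countable dense subset of its
positive cone. Let $E_n$ consist of all nonzero elements $(b-r)_+$, with $b$ in
this subset and $r>0$ rational. For each pair $b,b'$ in $\bigcup_{j\leq n}E_j$
choose $z\in\cQ$ with $bzb'\neq0$, and let $B_{n+1}$ be generated by $B_n$ and
these elements $z$. Let $B$ be the closure of $\bigcup_nB_n$. Every nonzero ideal
of $B$ meets $\bigcup_nE_n$, and therefore $B$ is prime.

Being separable and prime, $B$ has a faithful irreducible representation $\rho$
on a separable Hilbert space. Apply Theorem~\ref{T.Hadwin} to $\rho[S]$ and
$\rho(y)$. By taking real or imaginary parts, rescaling, and passing to a
subsequence, we may assume that the $T_k$ are self-adjoint contractions and that
$\|[T_k,\rho(y)]\|>c$ for some $c>0$ and all $k$. Lemma~\ref{L.convex} gives
self-adjoint contractions $h_k\in B$ such that $\|[h_k,x]\|\to0$ for $x\in S$ and
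$\|[h_k,y]\|>c$. By Lemma~\ref{L.window}, $y\notin S''$.

Now suppose $\cQ$ has nonzero ideals $I$ and $J$ with $I\cap J=0$. Choose
positive elements $b\in I$ and $b'\in J$ of norm one, and let $S=C^*(1,b+b')$. If
$h\in S'$, then $[h,b]=-[h,b']\in I\cap J$, and so $b\in S''$. The abelian
algebra $C^*(1,b,b')$ has characters that send $(b,b')$ to $(1,0)$ and to
$(0,1)$. They agree on $S$, and so $b\notin S$.
\end{proof}

The following fact is presumably known, and we include a proof.

\begin{lemma}\label{L.prime}
If $A$ is prime, then so is $\cQ$.
\end{lemma}

\begin{proof}
Let $x,y\in\cM$ satisfy $\|\pi(x)\|>1$ and $\|\pi(y)\|>1$. We need $z\in\cM$ such
that $xzy\notin A$. Choose pairwise orthogonal elements $b_k$ of the form
$e_n-e_m$ such that $b_ke_k=0$ and both $p_k=xb_k$ and $q_k=b_ky$ have norm
greater than $1$. Since $A$ is prime, there is an element $z_k$ of norm one in
$(p_k^*p_k-1)_+A(q_kq_k^*-1)_+$. Then $t_k=p_kz_kq_k$ belongs to $A$, has norm at
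least $1$, and converges to $0$ strictly. Passing to a subsequence, we may assume
$\|t_k^*t_l\|\leq4^{-l}$ for $k<l$. Let $z=\sum_kb_kz_kb_k$. Then
$xzy=\sum_kt_k$, and $\liminf_k\|t_k^*xzy\|\geq1$. Hence $xzy\notin A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.prime}]
Simple and primitive algebras are prime, so their coronas are prime by
Lemma~\ref{L.prime}. If $\cQ$ is prime, then by Theorem~\ref{T.bicommutant} the
bicommutant of a separable subalgebra is separable and cannot include $D$. Now
apply Theorem~\ref{T.tree}.
\end{proof}

\begin{corollary}\label{C.masa}
Assume CH. The atomic masa of the Calkin algebra has $2^{\fc}$ distinct images
under locally inner automorphisms. In particular, one of these images is not of
the form $\pi[C]$ for any masa $C$ of $\cB(H)$.
\end{corollary}

\begin{proof}
Let $H=\ell_2(\bbN\times\bbN)$, with basis $(\delta_{m,n})$, and let $D$ be the
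image of the diagonal operators in the Calkin algebra. Its projections are the
images $p_E$ of the coordinate projections, for $E\subseteq\bbN\times\bbN$. Let
$V\delta_{m,n}=\delta_{m,n+1}$, and let $W$ be an isometry that maps the basis
bijectively onto $\{\delta_{m,0}\mid m\in\bbN\}$. Let $S$ be generated by
$\pi(V)$, $\pi(W)$, and the projections $p_{\{m\}\times\bbN}$.

Suppose an automorphism $\Phi$ fixes $S$ pointwise and $\Phi[D]=D$. The
projections of $D$ that commute with $\pi(V)$ are exactly the $p_{X\times\bbN}$,
for $X\subseteq\bbN$. Since $X=\{m\mid p_{\{m\}\times\bbN}\leq p_{X\times\bbN}\}$,
each of them is fixed by $\Phi$. Every projection of $D$ has the form
$\pi(W)^*p_{X\times\bbN}\pi(W)$, and so $\Phi$ fixes $D$ pointwise.

Consequently the restriction of any automorphism $\Phi$ to $D$ is determined by
$\Phi[D]$ and the restriction of $\Phi$ to $S$. There are only $\fc$
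possibilities for the latter, and the first assertion follows from
Theorem~\ref{T.prime}. Each masa of $\cB(H)$ is singly generated as a von Neumann
algebra, so there are only $\fc$ of them.
\end{proof}

\section{Approximate units of projections}\label{S.projections}

In the presence of projections, the case left out by Theorem~\ref{T.main} can be
reduced to model theory. We use two standard facts. A reduced product
$\prod_nA_n/\bigoplus_nA_n$ is countably saturated (\cite{FS},
\cite[\S16.5]{Fa:Book}). A countably saturated metric structure of density
character $\aleph_1$ in a separable language has $2^{\aleph_1}$ automorphisms
(\cite[\S16.6]{Fa:Book}). Naming finitely many elements preserves countable
saturation, so these automorphisms can be required to fix a given finite set.

\begin{prop}\label{P.projections}
Assume CH. If $A$ has an approximate unit that is an increasing sequence of
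projections, then $\cQ$ has $2^{\fc}$ automorphisms.
\end{prop}

\begin{proof}
By Theorems~\ref{T.tree} and~\ref{T.center} we may assume that $\cQ$ has
continuous trace and that $S'$ is the center for some separable $S$. Let
$x_j\in\cM$ lift a dense subset of $S$. Take the $e_n$ to be strictly increasing
projections and let $r_n=e_{n+1}-e_n$. By Ramsey's theorem there is an infinite
$L\subseteq\bbN$ such that the spaces $r_mAr_n$, for distinct $m,n\in L$, are
either all nonzero or all zero.

Suppose they are all nonzero. Recursively choose convex combinations $f_k$ of the
$e_n$ and numbers $n_k\in L$ such that $\|[f_k,x_j]\|<2^{-k}$ for $j\leq k$, and
$n_k$ lies strictly between the indices used in $f_k$ and those used in
$f_{k+1}$. Then $H=\sum_k(f_{2k+1}-f_{2k})$ is a multiplier and $\pi(H)\in S'$.
Also, $Hr_{n_k}=r_{n_k}$ for even $k$ and $Hr_{n_k}=0$ for odd $k$. Choose
$y_k\in r_{n_{2k}}Ar_{n_{2k+1}}$ of norm one and let $Y=\sum_ky_k$. Then
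$[H,Y]=Y\notin A$, so $\pi(H)$ is not central. This is a contradiction.

Hence $r_mAr_n=0$ for distinct $m,n\in L$. With $q=\pi(\sum_{n\in L}r_n)$ we
therefore have
\[
C=q\cQ q\cong\textstyle\prod_{n\in L}r_nAr_n\big/\bigoplus_{n\in L}r_nAr_n.
\]
This algebra is countably saturated and nonseparable, so by CH it has density
character $\aleph_1$. The rank of $q$ is a locally constant function on the
spectrum of $\cQ$. Thus the ideal generated by $q$ is $z\cQ$ for a central
projection $z$. Since $q$ is full in the unital algebra $z\cQ$, there are $k$ and
a projection $p\in M_k(C)$ such that $z\cQ\cong(1\oplus p)M_{k+1}(C)(1\oplus p)$,
with $C$ corresponding to the upper left corner. Every automorphism of $C$ that
fixes the entries of $p$ extends to $z\cQ$, and then to $\cQ$ by the identity on
$(1-z)\cQ$. There are $2^{\aleph_1}=2^{\fc}$ such automorphisms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.main}]
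Under CH, Theorem~\ref{T.main} and Proposition~\ref{P.projections} give
$2^{\fc}$ automorphisms, and at most $\fc$ of them are trivial. The remaining
assertion is proved in \cite{Vi:Rigidity}.
\end{proof}

\section{Concluding remarks}

If $\cQ$ has continuous trace, then it is finitely generated over its center, and
so at most $\fc$ of its automorphisms fix the center pointwise. Hence $\cQ$ has
more than $\fc$ automorphisms if and only if more than $\fc$ homeomorphisms of
its spectrum preserve the associated bundle up to isomorphism. What
Theorem~\ref{T.main} leaves of \cite[Conjecture~1.2]{CF} is therefore a
topological question, to which unitaries have nothing to contribute.

The constructions in \cite{Fa:All} and \cite{CF} need only
$\mathfrak d=\aleph_1$ and $2^{\aleph_0}<2^{\aleph_1}$. We used the full strength
of CH in order to exhaust $\cM$ by $\aleph_1$ countable sets.

\begin{problem}
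For which separable $A$ do $\mathfrak d=\aleph_1$ and
$2^{\aleph_0}<2^{\aleph_1}$ imply that $\cQ(A)$ has nontrivial locally inner
automorphisms?
\end{problem}

By Theorem~\ref{T.prime}, ZFC cannot prove of any nonseparable subalgebra of the
Calkin algebra that all automorphisms are inner on it. The strongest rigidity
statement of this kind that might still be provable is thus the following one,
which goes back to the questions in \cite{PW} and \cite{Fa:All}.

\begin{problem}
Is every automorphism of the Calkin algebra locally inner?
\end{problem}

\end{document}
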